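# The Szlenk index is a Lipschitz invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Sz(Y) ≤ Sz(X) whenever the Banach space Y is a Lipschitz quotient of the Banach space X. In particular, the Szlenk index is invariant under Lipschitz isomorphisms, and two separable C(K) spaces are Lipschitz isomorphic only if they are linearly isomorphic. The method also shows that asymptotic uniform smoothness passes to Lipschitz quotients, that every Lipschitz quotient of $c_0$ is a linear quotient of $c_0$, and that every uniform quotient of $\ell_p$, $2<p<\infty$, is a linear quotient of $\ell_p$.

## 1. Introduction

Banach spaces are real and nonzero. They need not be separable. Balls are closed, and $\operatorname{cof}(X)$ is the set of closed finite-codimensional subspaces of $X$.

For a weak\*-compact set $K\subset X^*$, let $s_\varepsilon K$ be the set of points of $K$ all of whose relative weak\* neighbourhoods have diameter greater than $\varepsilon$. This derivation, like all others below, is iterated transfinitely, with intersections at limit ordinals. Let $\operatorname{Sz}_\varepsilon(X)$ be the least $\beta$ with $s_\varepsilon^\beta B_{X^*}=\emptyset$, or $\infty$ if there is none. The *Szlenk index* is $\operatorname{Sz}(X)=\sup_{\varepsilon>0}\operatorname{Sz}_\varepsilon(X)$.

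We use the following standard facts; see [Br, §1].

- $\operatorname{Sz}(X)<\infty$ if and only if $X$ is Asplund, that is, every continuous convex function on $X$ is Fréchet differentiable on a dense set.
- In that case each $\operatorname{Sz}_\varepsilon(X)$ is a successor ordinal and $\operatorname{Sz}(X)=\omega^\alpha$ for some $\alpha$. Here $\alpha=0$ exactly when $\dim X<\infty$.
- $\operatorname{Sz}(X\oplus Y)=\max\{\operatorname{Sz}(X),\operatorname{Sz}(Y)\}$.

For $0<c\le1$, call $f:X\to Y$ a *$c$-quotient map* if it is 1-Lipschitz and
$$f(B(x,r))\supset B(f(x),cr)\qquad(x\in X,\ r>0).$$
The space $Y$ is a *Lipschitz quotient* of $X$ if such a map exists for some $c$ [BJLPS]. This includes the case of Lipschitz isomorphic spaces. It is a *uniform quotient* of $X$ if there is a uniformly continuous surjection $f:X\to Y$ such that for every $r>0$ there is $r'>0$ with $f(B(x,r))\supset B(f(x),r')$ for all $x$.

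### Previous results

Bates, Johnson, Lindenstrauss, Preiss and Schechtman [BJLPS] proved that a Lipschitz quotient of an Asplund space is Asplund. Godefroy, Kalton and Lancien [GKL2] proved that the condition $\operatorname{Sz}(X)\le\omega$ is invariant under Lipschitz isomorphisms, and even under uniform homeomorphisms. Dutrieux [D1] used descriptive set theory to obtain a non-explicit function $\psi:\omega_1\to\omega_1$ such that $\operatorname{Sz}(Y)\le\psi(\operatorname{Sz}(X))$ for every Lipschitz quotient $Y$ of a separable Asplund space $X$.

Whether the index itself is a Lipschitz invariant is recorded as open by Baudier and Lancien [BaL, §8.7]. Cúth, Havelka, Rondoš and Sarı [CHRS] describe the problem as long-standing, and as open even for $C(K)$ spaces with $K$ countable. For those spaces the known case was the one in which one of them is isomorphic to $c_0$ [GKL1].

### New results

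**Theorem A.** *If $Y$ is a Lipschitz quotient of $X$, then $\operatorname{Sz}(Y)\le\operatorname{Sz}(X)$. In particular, Lipschitz isomorphic Banach spaces have the same Szlenk index.*

*More precisely, if $X$ is Asplund, $f:X\to Y$ is a $c$-quotient map, $0<\varepsilon\le2$, and $N>512/(c\varepsilon)^2$ is an integer, then*
$$\operatorname{Sz}_\varepsilon(Y)\le\operatorname{Sz}_{c\varepsilon/32}(X)\cdot N.$$

The conclusion fails for uniform homeomorphisms [R], and monotonicity fails for bi-Lipschitz embeddings [A].

**Corollary B.** *Let $K$ and $L$ be infinite compact metrizable spaces. Then $C(K)$ and $C(L)$ are Lipschitz isomorphic if and only if they are linearly isomorphic. Moreover, $C(L)$ is a Lipschitz quotient of $C(K)$ if and only if it is isomorphic to a complemented subspace of $C(K)$.*

The modulus of asymptotic uniform smoothness is
$$\bar\rho_X(t)=\sup_{\|x\|=1}\ \inf_{Z\in\operatorname{cof}(X)}\ \sup_{z\in B_Z}\|x+tz\|-1 .$$

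**Theorem C.** *Let $X$ be Asplund and let $f:X\to Y$ be a $c$-quotient map. Then $Y$ has a norm $|\cdot|$ with $\|\cdot\|\le|\cdot|\le c^{-1}\|\cdot\|$ and*
$$\bar\rho_{(Y,|\cdot|)}(ct/4)\le\bar\rho_X(t)\qquad(t>0).$$
*In particular, a Lipschitz quotient of a subspace of $c_0$ is isomorphic to a subspace of $c_0$.*

For Lipschitz isomorphisms this is due to [GKL1, GKL2]. Their proofs use the Gorelik principle, which is not available for quotient maps.

**Theorem D.**

1. *Every Lipschitz quotient of $c_0$ is isomorphic to a linear quotient of $c_0$.*
2. *For $2<p<\infty$, every uniform quotient of $\ell_p$ is isomorphic to a linear quotient of $\ell_p$.*

Dutrieux [D2] obtained the conclusion of part 1 for spaces that are Lipschitz isomorphic to a quotient of $c_0$ and whose dual has the approximation property. Part 2 settles the remaining range of a question of [BJLPS]. The case $p=2$ is in [BJLPS], and the case $1<p<2$ is due to Lima and Randrianarivony [LR]. For $p>2$ it was known that $\ell_2$ is not a *Lipschitz* quotient of $\ell_p$ [JLPS].

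### Method

Section 2 gives a substitute for the Gorelik principle. It requires only one scalar function $y^*\circ f$ to be almost affine on a ball. In Section 3 we use it to dominate one Szlenk derivation in $Y^*$ by one step of a slower, averaged derivation in $X^*$. Section 4 shows that the averaging costs only a finite factor on the right of the ordinal index. Apart from the standard facts above, the proof of Theorem A is self-contained.

Several ingredients have precedents. The sets $K^f$ of Section 3 generalize the dual norm of [GKL1], and the averaging of norms in Section 7 follows [GKL2]. Lemma 2.1 is the midpoint argument of [BJLPS, Theorem 2.3]. Theorem 4.1 strengthens the equality of the Szlenk and convex Szlenk indices, due to Lancien, Procházka and Raja [LPR].

## 2. Two elementary lemmas

The *oscillation* of a real function on a set is the difference between its supremum and its infimum there. For $f:X\to Y$, $x\in X$ and $r>0$, write
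$$f_{x,r}(w)=\frac{f(x+rw)-f(x)}r .$$

**Lemma 2.1.** *Let $g:X\to\mathbb R$, $e\in X$, $x^*\in X^*$ and $s,\tau>0$. Suppose that $g(e)-g(-e)\ge2x^*(e)-\tau$ and that, for all $z\in sB_X$,*
$$g(z)-g(-e)\le x^*(e+z)+\tau,\qquad g(e)-g(z)\le x^*(e-z)+\tau .$$
*Then $g-x^*$ has oscillation at most $3\tau$ on $sB_X$.*

*Proof.* With $G=g-x^*$, the hypotheses give
$$G(-e)-2\tau\le G(e)-\tau\le G(z)\le G(-e)+\tau.\qquad\square$$

**Lemma 2.2.** *Let $F:X\to Y$ be any map. Let $e\in X$, $x^*\in X^*$, $y^*\in Y^*$, $V\subset Y^*$ and $c,t,\kappa,\eta>0$. Assume that:*

1. *$F(\frac t2B_X)\supset\frac{ct}2B_Y$;*
2. *$y^*\circ F-x^*$ has oscillation at most $\eta$ on $(\|e\|+t)B_X$;*
3. *$0$ is in the weak\* closure of $V$, and $\|v^*\|>\kappa$ for all $v^*\in V$.*

*Then for every $Z\in\operatorname{cof}(X)$ there are $v^*\in V$, $u,u'\in X$ and $z\in B_Z$ such that*
$$\|u-u'-(e+tz)\|\le\eta,\qquad \langle y^*+v^*,F(u)-F(u')\rangle\ge x^*(e)+\frac{c\kappa t}2-3\eta .$$

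*Proof.* We choose $v_n^*\in V$ and $z_n\in\frac t2B_X$ recursively. By (3), first choose $v_n^*$ with
$$|\langle v_n^*,F(z_m-e)\rangle|\le\eta\qquad(m<n).$$
By (1), then choose $z_n$ with $\langle v_n^*,F(z_n)\rangle\ge c\kappa t/2$.

The sequence $(z_n+Z,\,x^*(z_n))$ is bounded in the finite-dimensional space $X/Z\times\mathbb R$. Hence there are $m<n$ with
$$\operatorname{dist}(z_n-z_m,Z)<\eta/2,\qquad |x^*(z_n-z_m)|\le\eta.$$
Since $\|z_n-z_m\|\le t$, the vector $z_n-z_m$ is within $\eta$ of $tB_Z$.

Take $u=z_n$, $u'=z_m-e$ and $v^*=v_n^*$. By (2),
$$\langle y^*,F(u)-F(u')\rangle\ge x^*(e+z_n-z_m)-\eta\ge x^*(e)-2\eta .$$
By construction, $\langle v^*,F(u)-F(u')\rangle\ge c\kappa t/2-\eta$. Add the two inequalities. $\square$

## 3. Transferring derivations through a Lipschitz quotient

In this section $X$ is Asplund and $f:X\to Y$ is a $c$-quotient map. Each $f_{x,r}$ is then a $c$-quotient map sending $0$ to $0$.

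For $K\subset B_{X^*}$ let $h_K(e)=\sup_{k\in K}k(e)$, with $h_\emptyset=-\infty$. If $K$ is weak\*-compact and convex, put
$$K^f=\{y^*\in Y^*:\ \langle y^*,f(u)-f(u')\rangle\le h_K(u-u')\ \text{ for all }u,u'\in X\}.$$
This set is weak\*-closed and convex. It is unchanged when $f$ is replaced by $f_{x,r}$, and $\emptyset^f=\emptyset$.

The set $(B_{X^*})^f$ is the unit ball of the norm $|y^*|=\operatorname{Lip}(y^*\circ f)$, which satisfies
$$c\|y^*\|\le|y^*|\le\|y^*\|.\tag{3.1}$$
Thus each $K^f$ is weak\*-compact, and $B_{Y^*}\subset(B_{X^*})^f$. Szlenk derivations in $Y^*$ always refer to the original norm.

For $y^*\in Y^*$ define
$$q_{y^*}(e)=\sup_{x\in X,\ r>0}\langle y^*,f_{x,r}(e)\rangle .$$
This function is positively homogeneous and subadditive, and $|q_{y^*}(e)|\le\|y^*\|\|e\|$. It is therefore convex and continuous. Moreover,
$$y^*\in K^f\iff q_{y^*}\le h_K .$$

**Proposition 3.1.** *Let $K\subset B_{X^*}$ be weak\*-compact and convex, let $\varepsilon>0$, and let $y^*\in s_\varepsilon(K^f)$. Then for all $e\in X$, $t>0$ and $Z\in\operatorname{cof}(X)$,*
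$$q_{y^*}(e)+\frac{c\varepsilon t}4\le\sup_{z\in B_Z}h_K(e+tz).$$

*Proof.* Write $q=q_{y^*}$. The set $K$ is nonempty, so $h_K$ is 1-Lipschitz and both sides are continuous in $e$. Since $X$ is Asplund, we may assume that $q$ has a Fréchet derivative $x^*$ at $e$. By homogeneity, $x^*(e)=q(e)$.

Fix $\eta>0$ and put $R=\|e\|+t$. Choose $s>0$ so small that, with $\tau=\eta s/(3R)$,
$$q(e+z)\le x^*(e+z)+\tau\qquad(\|z\|\le s).$$
By the definition of $q$, there are $x$ and $r$ such that $g=y^*\circ f_{x,r}$ satisfies $g(e)-g(-e)\ge2q(e)-\tau$. Also $g(u)-g(u')\le q(u-u')$ for all $u,u'$.

By Lemma 2.1, $g-x^*$ has oscillation at most $3\tau$ on $sB_X$. Put $F=f_{x,rs/R}$. Then $y^*\circ F-x^*$ has oscillation at most $3\tau R/s=\eta$ on $RB_X$.

Since $y^*\in s_\varepsilon(K^f)$, the set
$$V=\{v^*:\ \|v^*\|>\varepsilon/2,\ y^*+v^*\in K^f\}$$
has $0$ in its weak\* closure. Lemma 2.2 with $\kappa=\varepsilon/2$ gives $v^*\in V$, $u,u'\in X$ and $z\in B_Z$ with
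$$q(e)+\frac{c\varepsilon t}4-3\eta\le\langle y^*+v^*,F(u)-F(u')\rangle\le h_K(u-u')\le h_K(e+tz)+\eta .$$
Let $\eta\to0$. $\square$

For $0<\delta<1$ and weak\*-compact convex $K\subset B_{X^*}$, define the *averaged derivation*
$$m_\delta K=(1-\delta)K+\delta\,\overline{\operatorname{conv}}^{\,w^*}(s_\delta K).$$
This is a weak\*-compact convex subset of $K$. It is empty exactly when $s_\delta K$ is empty, and it is monotone in $K$.

**Proposition 3.2.** *Let $0<\varepsilon\le2$ and $\delta=c\varepsilon/8$. For every ordinal $\beta$,*
$$s_\varepsilon^\beta B_{Y^*}\subset(m_\delta^\beta B_{X^*})^f .$$

*Proof.* We first show that
$$s_\varepsilon(K^f)\subset(m_\delta K)^f.\tag{3.2}$$
Let $y^*\in s_\varepsilon(K^f)$ and $e\in X$. Put $h_0=h_K(e)$ and $h_1=h_{s_\delta K}(e)$, so that $h_1\le h_0$.

Fix $t,\eta>0$. By Proposition 3.1, for each $Z\in\operatorname{cof}(X)$ there are $z_Z\in B_Z$ and $k_Z\in K$ with
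$$k_Z(e+tz_Z)\ge q_{y^*}(e)+2\delta t-\eta .$$
Direct $\operatorname{cof}(X)$ by reverse inclusion. Then $z_Z\to0$ weakly. Pass to a subnet along which $k_Z\to k\in K$ weak\*.

If $k\notin s_\delta K$, then eventually $\|k_Z-k\|\le\delta$, so $\limsup k_Z(z_Z)\le\delta$. If $k\in s_\delta K$, then $k(e)\le h_1$, and $k_Z(z_Z)\le1$ for all $Z$. Letting $\eta\to0$, we obtain
$$q_{y^*}(e)+2\delta t\le\max\{h_0+\delta t,\ h_1+t\}.$$
This holds for all $t>0$, and by continuity for $t=0$.

Letting $t\to\infty$ shows that $h_1\ne-\infty$. Taking $t=h_0-h_1$ then gives
$$q_{y^*}(e)\le(1-\delta)h_0+\delta h_1=h_{m_\delta K}(e).$$
This proves (3.2).

Now use induction on $\beta$. The case $\beta=0$ follows from (3.1), and the successor step follows from (3.2). For the limit step, suppose that $q_{y^*}\le h_{K_\xi}$ for a decreasing family of weak\*-compact convex sets $K_\xi$. For each $e$, the compact sets $\{k\in K_\xi:k(e)\ge q_{y^*}(e)\}$ are nonempty and decreasing. They have a common point, so $y^*\in(\bigcap_\xi K_\xi)^f$. $\square$

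## 4. The averaged derivation terminates

The derivation $m_\delta$ moves $K$ only a fraction $\delta$ of the way towards $\overline{\operatorname{conv}}^{\,w^*}(s_\delta K)$. A step-by-step comparison therefore loses a factor $\omega$, which would not distinguish $\omega^n$ from $\omega^{n+1}$. The following purely linear result avoids this loss.

**Theorem 4.1.** *Let $0<\delta<1$, suppose that $\gamma=\operatorname{Sz}_{\delta/4}(X)<\infty$, and let $N>8/\delta^2$ be an integer. Then $m_\delta^{\gamma\cdot N}B_{X^*}=\emptyset$.*

We prove this by lifting the derivation to measures. Let $\Omega=B_{X^*}$ with the weak\* topology, and put
$$\Omega_\xi=s_{\delta/4}^\xi\Omega,\qquad L_\xi=\Omega_\xi\setminus\Omega_{\xi+1}.$$
Let $P$ be the compact convex set of Radon probability measures on $\Omega$, with the weak\* topology of $C(\Omega)^*$. We use two standard consequences of regularity.

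- **(M1)** The function $\mu\mapsto\mu(\Omega_\xi)$ is upper semicontinuous on $P$.
- **(M2)** For a limit ordinal $\lambda$, $\mu(\Omega_\lambda)=\inf_{\xi<\lambda}\mu(\Omega_\xi)$.

For a finite positive Radon measure $\sigma$ on $\Omega$, define $b(\sigma)\in X^*$ by $b(\sigma)(x)=\int k(x)\,d\sigma(k)$. Then $\|b(\sigma)\|\le\sigma(\Omega)$, and $b:P\to\Omega$ is affine, continuous and onto.

A *system* $\mathcal I$ is a finite family of pairwise disjoint nonempty ordinal intervals $[\xi_i,\xi_i+\lambda_i)$. We call the $\lambda_i$ its *lengths*. Put
$$G_{\mathcal I}(\nu,\mu)=\sum_i\big(\nu(\Omega_{\xi_i})-\mu(\Omega_{\xi_i+\lambda_i})\big)\qquad(\nu,\mu\in P).$$
This function is jointly affine. Since the intervals are disjoint, $G_{\mathcal I}(\mu,\mu)\le1$. By (M1), given $\mu$ and $\eta>0$, all $\mu'$ in some neighbourhood of $\mu$ satisfy
$$G_{\mathcal I}(\nu,\mu)\le G_{\mathcal I}(\nu,\mu')+\eta\qquad\text{for every }\nu\in P.\tag{4.1}$$

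Let $Q\subset P$ be closed and convex, let $0\le\theta<1$, and let $\lambda\ge1$ be an ordinal. Define $D_{\theta,\lambda}Q$ to be the set of $\mu\in Q$ such that
$$\inf_{\nu\in U\cap Q}G_{\mathcal I}(\nu,\mu)\le1-\theta\tag{4.2}$$
for every open $U\ni\mu$ and every system $\mathcal I$ with lengths at most $\lambda$. Write $D_\theta=D_{\theta,1}$, and write $D_\theta^\beta$ for its transfinite iterates.

**Lemma 4.2.** *Let $Q\subset P$ be closed and convex.*

1. *$D_\theta Q$ is closed and convex, and $(1-t)Q+tD_\theta Q\subset D_{t\theta}Q$ for $0<t<1$.*
2. *$s_\delta(b(Q))\subset b(D_{\delta/8}Q)$.*
3. *$m_\delta(b(Q))\subset b(D_{\delta^2/8}Q)$.*

*Proof.* (1) Let $\mu$ be in the closure of $D_\theta Q$. Fix an open $U\ni\mu$, a system $\mathcal I$ with lengths 1, and $\eta>0$. Choose $\mu'\in U\cap D_\theta Q$ satisfying (4.1). Applying (4.2) to $\mu'$ and $U$ gives $\inf_{\nu\in U\cap Q}G_{\mathcal I}(\nu,\mu)\le1-\theta+\eta$. Hence $D_\theta Q$ is closed.

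Since $G_{\mathcal I}$ is jointly affine and convex combinations are continuous,
$$(1-t)D_{\theta_0}Q+tD_{\theta_1}Q\subset D_{(1-t)\theta_0+t\theta_1}Q .$$
Also $D_0Q=Q$, as one sees by taking $\nu=\mu$. The remaining assertions of (1) follow.

(2) Let $x^*\in s_\delta(b(Q))$. There is a net $(\nu_j)$ in $Q$ with $b(\nu_j)\to x^*$ weak\* and $\|b(\nu_j)-x^*\|>\delta/2$. We may assume that $\nu_j\to\mu\in Q$, so that $b(\mu)=x^*$. We show that $\mu\in D_{\delta/8}Q$.

Let $\mathcal I=\{[\xi,\xi+1):\xi\in E\}$ with $E$ finite. Pass to a subnet such that, for each $\xi\in E$, the restrictions $\nu_j|_{\Omega_\xi}$ converge to a measure $\sigma_\xi$. This measure is concentrated on $\Omega_\xi$, satisfies $\sigma_\xi\le\mu$, and has mass $\lim_j\nu_j(\Omega_\xi)$. Therefore
$$\lim_jG_{\mathcal I}(\nu_j,\mu)\le\sum_{\xi\in E}\sigma_\xi(L_\xi).$$
By inner regularity, it suffices to prove that $\sum_{\xi\in E}\sigma_\xi(C_\xi)\le1-\delta/8$ for all compact sets $C_\xi\subset L_\xi$.

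Cover $C_\xi$ by finitely many open sets $W_{\xi,i}\subset\Omega$ with $\operatorname{diam}(W_{\xi,i}\cap\Omega_\xi)\le\delta/4$. Then $W_{\xi,i}\cap\Omega_\xi\subset L_\xi$. Choose continuous functions $\varphi_{\xi,i}\ge0$ on $\Omega$, vanishing off $W_{\xi,i}$, such that $\sum_i\varphi_{\xi,i}\le1$ with equality on $C_\xi$. Put
$$\nu_{j,\xi,i}=\varphi_{\xi,i}\,\nu_j|_{\Omega_\xi},\qquad \sigma_{\xi,i}=\varphi_{\xi,i}\,\sigma_\xi,\qquad a_{\xi,i}=\sigma_{\xi,i}(\Omega).$$
The measures $\nu_{j,\xi,i}$ and $\sigma_{\xi,i}$ are concentrated on the same set of diameter at most $\delta/4$, and the mass of $\nu_{j,\xi,i}$ tends to $a_{\xi,i}$. Hence
$$\limsup_j\|b(\nu_{j,\xi,i})-b(\sigma_{\xi,i})\|\le a_{\xi,i}\,\delta/4 .$$

The sets $L_\xi$ are disjoint, so $\sum_{\xi,i}\varphi_{\xi,i}1_{\Omega_\xi}\le1$. Consequently $\nu_j-\sum\nu_{j,\xi,i}$ and $\mu-\sum\sigma_{\xi,i}$ are positive measures. With $a=\sum a_{\xi,i}\le1$, the second has mass $1-a$, and the mass of the first tends to $1-a$. It follows that
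$$\frac\delta2\le\limsup_j\|b(\nu_j)-b(\mu)\|\le\frac\delta4+2(1-a).$$
Thus $\sum_\xi\sigma_\xi(C_\xi)\le a\le1-\delta/8$, as required.

(3) The set $b(D_{\delta/8}Q)$ is weak\*-compact and convex. By (2) it contains $\overline{\operatorname{conv}}^{\,w^*}(s_\delta(b(Q)))$. Apply (1) with $t=\delta$. $\square$

The essential feature of the next lemma is that $\theta$ does not deteriorate.

**Lemma 4.3.** *For every closed convex $Q\subset P$ and every ordinal $\alpha$,*
$$D_\theta^{\omega^\alpha}Q\subset D_{\theta,\omega^\alpha}Q .$$

*Proof.* We use induction on $\alpha$, for all $Q$ simultaneously. The case $\alpha=0$ is the definition.

Let $\alpha>0$ and $\mu\in D_\theta^{\omega^\alpha}Q$. We must verify (4.2) for an open $U\ni\mu$ and a system $\mathcal I$ with lengths at most $\omega^\alpha$. By (M2), we can lower the right endpoints of the intervals of length exactly $\omega^\alpha$ while changing $G_{\mathcal I}(\cdot,\mu)$ by an arbitrarily small constant. We may therefore assume that all lengths are less than $\omega^\alpha$.

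Then there are $\beta<\alpha$ and $k\in\mathbb N$ such that all lengths are at most $\omega^\beta\cdot k$. Cut each interval into finitely many consecutive intervals of length at most $\omega^\beta$. Let $\mathcal J$ be the resulting system, and let $E$ be the finite set of interior cut points. With $\Psi(\nu)=\sum_{\zeta\in E}\nu(\Omega_\zeta)$, we have $0\le\Psi\le|E|$ and
$$G_{\mathcal J}(\nu,\nu')=G_{\mathcal I}(\nu,\nu')+\Psi(\nu)-\Psi(\nu').\tag{4.3}$$

Fix $\eta>0$, and shrink $U$ so that (4.1) holds for all $\mu'\in U$. Fix $n\in\mathbb N$ and put
$$Q_j=D_\theta^{\omega^\beta\cdot(n-j)}Q\qquad(0\le j\le n).$$
Then $\mu_0:=\mu\in Q_0$. By the induction hypothesis,
$$Q_j=D_\theta^{\omega^\beta}Q_{j+1}\subset D_{\theta,\omega^\beta}Q_{j+1}\qquad(j<n).$$
We can therefore choose successively $\mu_{j+1}\in U\cap Q_{j+1}$ with $G_{\mathcal J}(\mu_{j+1},\mu_j)\le1-\theta+\eta$. By (4.1) and (4.3),
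$$G_{\mathcal I}(\mu_{j+1},\mu)\le1-\theta+2\eta+\Psi(\mu_j)-\Psi(\mu_{j+1}).$$
Averaging over $0\le j<n$ gives
$$\inf_{\nu\in U\cap Q}G_{\mathcal I}(\nu,\mu)\le1-\theta+2\eta+|E|/n .$$
Let $n\to\infty$ and then $\eta\to0$. $\square$

*Proof of Theorem 4.1.* Put $\theta=\delta^2/8$. By Lemma 4.2(3) and induction, using compactness at limit ordinals,
$$m_\delta^\beta B_{X^*}\subset b(D_\theta^\beta P)\qquad\text{for all }\beta.$$
Choose $\alpha$ and an integer $k\ge1$ with $\omega^\alpha\cdot k\le\gamma<\omega^\alpha\cdot(k+1)$. Let
$$\Phi(\mu)=\sum_{l=1}^k\mu(\Omega_{\omega^\alpha\cdot l})\in[0,k].$$
Consider the system $\mathcal I$ of intervals $[\omega^\alpha\cdot l,\ \omega^\alpha\cdot(l+1))$, $0\le l\le k$. Since $\Omega_0=\Omega$ and $\Omega_{\omega^\alpha\cdot(k+1)}=\emptyset$,
$$G_{\mathcal I}(\nu,\mu)=1+\Phi(\nu)-\Phi(\mu).$$
Lemma 4.3 shows that $\Phi(\mu)\ge\theta+\inf_Q\Phi$ whenever $Q$ is closed and convex and $\mu\in D_\theta^{\omega^\alpha}Q$.

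Iterating $kN$ times, we find that $\Phi\ge kN\theta>k$ on $D_\theta^{\omega^\alpha\cdot kN}P$. This set is therefore empty. Since $\omega^\alpha\cdot kN\le\gamma\cdot N$, the theorem follows. $\square$

## 5. Proofs of Theorem A, Corollary B and Theorem C

*Proof of Theorem A.* The quantitative estimate follows from Proposition 3.2 and Theorem 4.1, with $\delta=c\varepsilon/8$.

It remains to deduce that $\operatorname{Sz}(Y)\le\operatorname{Sz}(X)$. If $X$ is not Asplund, there is nothing to prove. If $\dim X<\infty$, then the compact set $f(B_X)$ contains a ball, so $\dim Y<\infty$.

Otherwise $\operatorname{Sz}(X)=\omega^\alpha$ with $\alpha\ge1$. The ordinal $\operatorname{Sz}_{c\varepsilon/32}(X)$ is a successor, so it is less than $\omega^\alpha$. The ordinals below $\omega^\alpha$ are closed under addition. Hence $\operatorname{Sz}_\varepsilon(Y)<\omega^\alpha$ for every $\varepsilon$. $\square$

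*Proof of Corollary B.* If $K$ is uncountable, then $C(K)$ is isomorphic to $C[0,1]$ by Milutin's theorem, and its index is $\infty$. If $K$ is countably infinite, then $C(K)$ is isomorphic to $C([0,\omega^{\omega^\alpha}])$ for some countable $\alpha$ by the Bessaga–Pełczyński theorem. Its index is then $\omega^{\alpha+1}$ by Samuel's theorem. See [Ro] for all three results.

Thus the Szlenk index determines these spaces up to linear isomorphism, and the first assertion follows from Theorem A.

If $C(L)$ is a Lipschitz quotient of $C(K)$, then by Theorem A the space $C(K\sqcup L)=C(K)\oplus C(L)$ has the same index as $C(K)$. It is therefore isomorphic to $C(K)$. The converse is immediate. $\square$

*Proof of Theorem C.* The set $A=(B_{X^*})^f$ is weak\*-closed. By (3.1), it is the dual ball of a norm $|\cdot|$ on $Y$ with $\|\cdot\|\le|\cdot|\le c^{-1}\|\cdot\|$. Since $|y^*|=\sup_{\|e\|=1}q_{y^*}(e)$, Proposition 3.1 gives
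$$|y^*|+c\varepsilon t/4\le1+\bar\rho_X(t)\qquad(y^*\in s_\varepsilon A).\tag{5.1}$$

Let $|y|=1$, and suppose that
$$l<\inf_{W\in\operatorname{cof}(Y)}\ \sup_{w\in W,\ |w|\le1}|y+ctw/4| .$$
There are a weakly null net $(w_j)$ with $\|w_j\|\le|w_j|\le1$ and functionals $y_j^*\in A$ such that $y_j^*(y+ctw_j/4)>l$. Pass to a subnet with $y_j^*\to y^*\in A$ weak\* and $\|y_j^*-y^*\|\to d$. Then
$$l\le|y^*|+cdt/4 .$$
If $d=0$, the right side is at most 1. If $d>0$, then $y^*\in s_\varepsilon A$ for all $0<\varepsilon<d$, and (5.1) applies. In both cases $l\le1+\bar\rho_X(t)$, which proves the estimate.

If $X\subset c_0$, then $X$ is Asplund and $\bar\rho_X(1)=0$. Hence $Y$ is separable and $\bar\rho_{(Y,|\cdot|)}(c/4)=0$. A separable space whose modulus $\bar\rho$ vanishes at some positive number is isomorphic to a subspace of $c_0$ ([GKL1]; see also [JLPS]). $\square$

## 6. Lipschitz quotients of $c_0$

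We need a linear lemma, proved by a blocking argument in the style of Johnson and Zippin. No approximation property is assumed.

**Lemma 6.1.** *If $Y$ is a closed subspace of $c_0$ and $Y^*$ embeds isomorphically into $\ell_1$, then $Y$ is isomorphic to a quotient of $c_0$.*

*Proof.* Choose $T:Y^*\to\ell_1$ and $a>0$ with $2a\|y^*\|\le\|Ty^*\|\le\|y^*\|$. We shall replace $T$ by a weak\*-continuous embedding.

Let $\pi:\ell_1\to Y^*$ be the restriction map. Let $P_n$ be the projection of $\ell_1$ onto its first $n$ coordinates, with $P_0=0$, and let $R_n=I-P_n$. We begin with two observations.

**(a)** *Given $m$ and $\eta>0$, for all sufficiently large $n$ we have*
$$\|R_mT\pi x\|\ge a\|\pi x\|-\eta\|x\|\qquad(x\in R_n\ell_1).$$

Otherwise there are weak\*-null unit vectors $x_k$ such that $u_k=\pi x_k$ satisfies $\|R_mTu_k\|<a\|u_k\|-\eta$. We may assume that $\|u_k\|\to l$ and that $(P_mTu_k)$ converges. Then
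$$2a\|u_k-u_j\|\le\|P_mT(u_k-u_j)\|+a\|u_k\|+a\|u_j\|-2\eta .$$
Let $j\to\infty$, using $\liminf_j\|u_k-u_j\|\ge\|u_k\|$, and then let $k\to\infty$. This gives $2al\le2al-2\eta$, a contradiction.

**(b)** *Given $m,n$ and $\eta>0$, there are $M\ge1$ and a weak\*-continuous operator $S:Y^*\to\ell_1^M\subset\ell_1$ with $\|S\|\le2$ and $\|(S-R_mT)\pi P_n\|\le\eta$. Moreover, $\|S\pi R_k\|\to0$ as $k\to\infty$.*

For large $M$, the operator $S'=P_MR_mT$ has the required approximation property and norm at most 1. Apply the principle of local reflexivity to the finite-dimensional range of $S'^*:\ell_\infty^M\to Y^{**}$. This yields a weak\*-continuous $S$ of norm at most 2 that agrees with $S'$ on $\pi P_n\ell_1$. The last assertion holds because $S\pi$ maps the unit vector basis of $\ell_1$ to a norm-null sequence.

Fix an integer $N\ge2$ with $(a+4)/N\le a/4$. Fix numbers $\eta_i>0$, indexed by the integers $i>-N$, with $\sum\eta_i\le a/20$. Put $m_i=n_i=0$ for $i\le0$. For $j=1,2,\dots$, and with $i=j-N$, make the following choices in order.

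1. Choose $m_j$ with $\|R_{m_j}T\pi P_{n_{j-1}}\|\le\eta_j$.
2. Choose $S_i:Y^*\to\ell_1^{M_i}$ by (b), for the data $(m_i,n_{j-1},\eta_i)$.
3. Choose $n_j>n_{j-1}$ such that (a) holds for $(m,n,\eta)=(m_j,n_j,\eta_j)$ and $\|S_i\pi R_{n_j}\|\le\eta_i$.

For $-N<j\le0$, the inequalities in step 1 and in (a) hold trivially.

Let $\|y^*\|=1$. By the Hahn–Banach theorem, $y^*=\pi x$ with $\|x\|=1$. Put
$$x_i=(P_{n_i}-P_{n_{i-1}})x,\qquad w_i=x_{i+1}+\dots+x_{i+N-1}.$$
For every $i>-N$,
$$x=P_{n_{i-1}}x+x_i+w_i+x_{i+N}+R_{n_{i+N}}x .$$
The construction gives
$$\|S_i\pi P_{n_{i-1}}x\|\le2\eta_i,\qquad\|S_i\pi R_{n_{i+N}}x\|\le\eta_i,\qquad\|S_i\pi w_i\|\ge a\|\pi w_i\|-2\eta_i .$$
Hence
$$a\|\pi w_i\|-2\|x_i\|-2\|x_{i+N}\|-5\eta_i\ \le\ \|S_iy^*\|\ \le\ 2\sum_{l=i}^{i+N}\|x_l\|+3\eta_i .$$
The upper estimate yields $\sum_i\|S_iy^*\|\le2(N+1)+a$.

For the lower estimate, choose a residue class $E$ modulo $N$ in $\{i:i>-N\}$ with $\sum_{i\in E}\|x_i\|\le1/N$. Since $x=\sum_{i\in E}(x_i+w_i)$, we have $\sum_{i\in E}\|\pi w_i\|\ge1-1/N$. Thus
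$$\sum_i\|S_iy^*\|\ge a-\frac{a+4}N-\frac a4\ge\frac a2 .$$

So $S=(S_i)_i$ embeds $Y^*$ isomorphically into $(\bigoplus_i\ell_1^{M_i})_1=\ell_1$. Each coordinate of $S$ is weak\*-continuous, so $S=U^*$ for some operator $U:c_0\to Y$. Since $U^*$ is bounded below, $U$ is onto. $\square$

*Proof of Theorem D(1).* Let $f:c_0\to Y$ be a $c$-quotient map. By Theorem C, $Y$ is isomorphic to a subspace of $c_0$. In particular, $Y^*$ has a norm-dense sequence $(y_n^*)$.

Lindenstrauss and Preiss [LP] proved that every countable family of real Lipschitz functions on $c_0$ has a common point of Fréchet differentiability. Let $x$ be such a point for the functions $y_n^*\circ f$. Fréchet differentiability at $x$ is preserved under limits in the Lipschitz seminorm, so every $y^*\circ f$ is Fréchet differentiable at $x$.

The map $Ty^*=(y^*\circ f)'(x)\in\ell_1$ is linear, and $\|Ty^*\|\le\|y^*\|$. Since $f_{x,r}(B_{c_0})\supset cB_Y$,
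$$\|Ty^*\|=\lim_{r\to0}\ \sup_{\|w\|\le1}\langle y^*,f_{x,r}(w)\rangle\ge c\|y^*\| .$$
Apply Lemma 6.1. $\square$

## 7. Uniform quotients of $\ell_p$

Fix $2<p<\infty$. We use two published theorems.

- **[BJLPS].** Every uniform quotient of $L_p[0,1]$ is isomorphic to a linear quotient of $L_p[0,1]$. This applies in particular to uniform quotients of $\ell_p$.
- **Johnson [J, §III].** Let $Y$ be isomorphic to a quotient of $L_p[0,1]$. Suppose there is $\lambda$ such that every normalized weakly null sequence in $Y$ has a subsequence $(w_j)$ with $\|\sum_{j=1}^nw_j\|\le\lambda n^{1/p}$ for all $n$. Then $Y$ is isomorphic to a quotient of $\ell_p$.

Johnson's theorem is used in the same way in [GKL2, Theorem 5.8]. To prove Theorem D(2), it suffices to verify its subsequence condition.

Let $f:\ell_p\to Y$ be a uniform quotient map. Then $Y$ is separable, and $f$ is Lipschitz and co-Lipschitz for large distances [LR, §3]. After multiplying $f$ by a constant, there is $0<c\le1$ with
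$$\|f(u)-f(u')\|\le\max\{\|u-u'\|,1\},\qquad f(B(x,r))\supset B(f(x),cr)\quad(r\ge1).$$
For $R\ge1$ put
$$|y^*|_R=\sup\left\{\frac{\langle y^*,f(u)-f(u')\rangle}{\|u-u'\|}:\ \|u-u'\|\ge R\right\}.$$
These are weak\* lower semicontinuous norms, nonincreasing in $R$, and
$$c\|y^*\|\le|y^*|_R\le\|y^*\|.$$
For the lower bound, take $r>R/c$ and $\|y\|=1$. Choose $u\in B(0,r)$ with $f(u)-f(0)=cry$. Then $\|u\|\ge cr>R$, so the pair $(u,0)$ is admissible in the supremum.

**Lemma 7.1.** *Let $0<t\le1$ and $0<\eta\le1/2$. There are $\tau>0$ and $A>1$ with the following property. Suppose that $R\ge1$, $\|y^*\|\le1/c$ and*
$$|y^*|_R-|y^*|_{AR}<\tau/2.\tag{7.1}$$
*If $y_j^*\to y^*$ weak\*, $\|y_j^*-y^*\|\to d$ and $|y_j^*|_R\to l$, then*
$$|y^*|_R+cdt/2\le(1+t^p+2\eta)\,l+3\eta .$$

*Proof.* By uniform smoothness of $\ell_p$, choose $0<s\le1/2$ such that, with $\tau=\eta s/6$,
$$\|e+z\|\le e^*(e+z)+c\tau\qquad(\|e\|=1,\ \|z\|\le s),$$
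where $e^*$ is the norming functional of $e$. Put $A=8/(st)$.

The assertion is trivial if $d=0$, so assume $d>0$. Put $a=|y^*|_R\le1/c$. By (7.1) there are $x\in\ell_p$, a unit vector $e$ and $r\ge AR/2$ such that $g=y^*\circ f_{x,r}$ satisfies $g(e)-g(-e)\ge2a-\tau$.

Let $x^*=ae^*$. For $\|z\|\le s$ we have $r\|e\pm z\|\ge R$. Hence
$$g(z)-g(-e)\le a\|e+z\|\le x^*(e+z)+\tau,$$
and likewise $g(e)-g(z)\le x^*(e-z)+\tau$.

Put $r'=rs/2\ge2R/t$ and $F=f_{x,r'}$. By Lemma 2.1, $y^*\circ F-x^*$ has oscillation at most $6\tau/s=\eta$ on $2B_{\ell_p}$. Since $r't/2\ge1$, condition (1) of Lemma 2.2 also holds.

Let $Z$ consist of the vectors in $\ker e^*$ that vanish on a fixed initial segment of coordinates. If this segment is long enough, then
$$1\le\|e+tz\|\le1+t^p+\eta\qquad(z\in B_Z).$$
Take $0<\kappa<d$, and apply Lemma 2.2 to $V=\{y_j^*-y^*:j\ge j_0\}$ with $j_0$ large. We obtain $j\ge j_0$ and $u,u'$ with $1/2\le\|u-u'\|\le1+t^p+2\eta$ and
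$$a+c\kappa t/2-3\eta\le\langle y_j^*,F(u)-F(u')\rangle\le|y_j^*|_R\,(1+t^p+2\eta).$$
The last inequality uses $r'\|u-u'\|\ge R$. Let $j_0\to\infty$ and then $\kappa\to d$. $\square$

*Proof of Theorem D(2).* Fix $n\in\mathbb N$. Apply Lemma 7.1 with $t=n^{-1/p}$ and $\eta=1/(6n)$. Choose an integer $J\ge4/(c^2\tau\eta)$, and put
$$|y^*|=\frac1J\sum_{k=0}^{J-1}|y^*|_{A^k}.$$
This is the dual of a norm $|\cdot|$ on $Y$ with $\|\cdot\|\le|\cdot|\le c^{-1}\|\cdot\|$.

Suppose that $|y_j^*|\le1$, $y_j^*\to y^*$ weak\* and $\|y_j^*-y^*\|\to d$. Then $\|y^*\|\le1/c$ and $d\le2/c$. Pass to a subsequence along which $|y_j^*|_{A^k}$ converges for each $k<J$.

Condition (7.1) with $R=A^k$ fails for at most $2/(c\tau)$ values of $k$. For these values use the bound $|y^*|_{A^k}+cdt/2\le2/c$, and for the others use Lemma 7.1. Averaging over $k$ gives
$$|y^*|+cdt/2\le1+t^p+6\eta=1+2/n.\tag{7.2}$$

Now let $y\in Y$, and let $(w_j)$ be weakly null with $\|w_j\|\le1$. Choose $y_j^*$ with $|y_j^*|\le1$ and $y_j^*(y+w_j)=|y+w_j|$. Every subsequence has a further subsequence along which $y_j^*\to y^*$ weak\* and $\|y_j^*-y^*\|\to d$. Along it, $\limsup|y+w_j|\le|y^*||y|+d$. By (7.2),
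$$\limsup_j|y+w_j|\le(1+2/n)\max\{|y|,\ 2/(ct)\}.$$
Apply this $n$ times, starting from $y=0$. We find $j_1<\dots<j_n$ with
$$\|w_{j_1}+\dots+w_{j_n}\|\le(1+3/n)^n\,\frac2{ct}\le Cn^{1/p},\qquad C=\frac{2\exp(3)}c.\tag{7.3}$$

The constant $C$ does not depend on $n$, and the argument applies to every subsequence of $(w_j)$. By Ramsey's theorem, for each $n$, every subsequence has a further subsequence in which all sums of $n$ distinct terms satisfy (7.3).

Diagonalizing, we obtain one subsequence with the following property: for every $k$, all sums of $n\le2^k$ distinct terms with indices greater than $k$ have norm at most $Cn^{1/p}$. Taking $k=\lceil\log_2n\rceil$, this subsequence satisfies
$$\Big\|\sum_{j=1}^nw_j\Big\|\le\lceil\log_2n\rceil+Cn^{1/p}\le\lambda n^{1/p}\qquad(n\ge1),$$
where $\lambda$ depends only on $c$ and $p$. The two theorems quoted at the start of this section complete the proof. $\square$
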